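\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbf{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cExt}{\mathcal{E}\!\mathit{xt}}
\newcommand{\Sdim}{\operatorname{\overline{Sdim}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
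\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Bs}{Bs}

\title[Minimal models of surfaces in the derived category]{Running the minimal model program of a non-ruled surface in its derived category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that bicanonical forms force the orthogonal complement of an exceptional object to have large Serre dimension. From this we obtain a categorical form of Castelnuovo's contraction criterion. On any surface of non-negative Kodaira dimension, the complement of an exceptional object has upper Serre dimension less than $3$ if and only if, up to an autoequivalence, the object is the structure sheaf of a $(-1)$-curve. Hence removing exceptional objects without raising the Serre dimension always terminates at the derived category of the minimal model, also when $p_g=q=0$.
\end{abstract}

\maketitle
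\tableofcontents

\section{Introduction}

The minimal model program (MMP) for surfaces rests on Castelnuovo's criterion, which tells us which curves can be blown down. The purpose of this paper is to prove its counterpart for the bounded derived category $\D(X)$ of coherent sheaves. We decide, in terms of the triangulated category alone, which exceptional objects can be ``blown down''.

According to the DK hypothesis (see~\cite{Kaw}), each step of an MMP should give a semiorthogonal decomposition (SOD). The basic case is the contraction $g\colon X\to X'$ of a $(-1)$-curve $C$, for which Orlov's theorem~\cite{Orl} gives
\begin{equation}\label{eq:orlov}
\D(X)=\langle g^*\D(X'),\cO_C\rangle .
\end{equation}
To read the MMP off the category one needs the converse
\begin{equation}\label{eq:converse}
\mathrm{SOD}\Rightarrow\mathrm{MMP},
\end{equation}
understood up to autoequivalences of $\D(X)$. Already for surfaces it fails in two ways.

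\begin{example}\label{ex:acyclic}
If $p_g(X)=q(X)=0$, then $\cO_X$ is exceptional, even when $X$ is minimal.
\end{example}

\begin{example}\label{ex:total}
Blow up a point of any non-ruled surface, and then two distinct points of the exceptional curve. If $W$ is the total transform of the first exceptional curve, then $\cO_W$ is exceptional. The resulting SOD is obtained from Orlov's by mutations, but we will see that no autoequivalence takes it to the form~\eqref{eq:orlov}. So~\eqref{eq:converse} fails in every non-ruled birational class.
\end{example}

In the introduction of~\cite{Oka}, Okawa proposed that~\eqref{eq:converse} should still hold for ``almost all'' varieties, and asked for a precise formulation. For surfaces of non-negative Kodaira dimension he also proposed that all SODs are induced by exceptional collections. This directs attention to the decompositions $\D(X)=\langle E^\perp,E\rangle$ with $E$ exceptional. For these we determine exactly when~\eqref{eq:converse} holds, with no surface of non-negative Kodaira dimension excluded.

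Our point of view is that a step of the MMP does not increase the dimension, and that one should ask the same of an SOD. We measure dimension by the \emph{upper Serre dimension} $\Sdim$ of Elagin and Lunts (Definition~\ref{def:sdim}). It is an invariant of the abstract triangulated category, so it does not see the embedding into $\D(X)$, and it satisfies $\Sdim\D(X)=\dim X$.

\begin{theorem}[$=$ Theorem~\ref{thm:main}]\label{thm:main-intro}
Let $X$ be a smooth projective complex surface with $\kappa(X)\ge0$, and let $E\in\D(X)$ be an exceptional object. The following are equivalent.
\begin{enumerate}[\upshape(1)]
\item $\Sdim E^\perp<3$.
\item $\Sdim E^\perp=2$.
\item $E^\perp$ is equivalent to the derived category of a smooth projective surface.
\item Some autoequivalence of $\D(X)$ takes $E$ to $\cO_C$ for a $(-1)$-curve $C\subset X$.
\end{enumerate}
\end{theorem}

Since the category $E^\perp$ in Theorem~\ref{thm:main-intro} is the derived category of a blow-down, the criterion can be iterated. We obtain an MMP that makes no reference to $X$ and whose outcome is independent of all choices.

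\begin{theorem}[$=$ Corollary~\ref{cor:mmp}]\label{thm:mmp-intro}
Let $X$ be as above, with minimal model $Y$. Starting from $\D(X)$, repeatedly replace the category by the orthogonal of an exceptional object, subject only to the condition that $\Sdim$ does not increase. Then every category which occurs is the derived category of a blow-down of $X$. The process stops after exactly $\rho(X)-\rho(Y)$ steps, at a category equivalent to $\D(Y)$.
\end{theorem}

The mechanism behind these results works in any dimension. Kawatani and Okawa~\cite{KO,Oka} showed that canonical forms prevent SODs from existing. Bicanonical forms cannot do that, as Enriques surfaces show. We prove that they raise the Serre dimension instead.

\begin{theorem}[$=$ Corollary~\ref{cor:baselocus}]\label{thm:baselocus-intro}
Let $X$ be a smooth projective variety of dimension $n\ge2$ and $E\in\D(X)$ an exceptional object with $\Sdim E^\perp<2n-1$. Then $\Supp E$ is contained in the base locus of $\omega_X^{2}$. It is even contained in the relative base locus $\Bs_f(\omega_X^{2})$ for any morphism $f$ which contracts $\Supp E$ to a point.
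\end{theorem}

The bound $2n-1$ is sharp (Remark~\ref{rem:sharp}). We also obtain a categorical form of Castelnuovo's other criterion: a surface with $p_g=q=0$ is rational if and only if $\Sdim\cO_X^\perp\le2$ (Corollary~\ref{cor:rational}).

Here is an outline of the proof of Theorem~\ref{thm:main-intro}. Objects with full support are handled by Theorem~\ref{thm:baselocus-intro}. If $E$ is a torsion object, we show that the annihilator of its identity morphism defines the total transform $W$ of a $(-1)$-curve. If $W$ contains a curve of self-intersection $\le-3$, then $\omega_X^2$ has a useful section on the scheme $W$, although $W$ lies in the bicanonical base locus, and again $\Sdim E^\perp\ge3$. Otherwise $W$ is a chain of $(-2)$-curves ending in a $(-1)$-curve, and we reduce $E$ to the last curve by spherical twists.

Two things are not proved here. We do not treat SODs in which neither component is generated by one exceptional object, beyond the iteration in Theorem~\ref{thm:mmp-intro}; in particular we do not settle Okawa's proposal on exceptional collections. In dimension $\ge3$ we prove lower bounds for the Serre dimension, but no classification.

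\subsection*{Relations to other works}

The indecomposability of minimal surfaces with $p_g>0$ or $q>0$ was established in~\cite{KO}, \cite{Oka} and finally by Pirozhkov~\cite{Pir2}. That settles~\eqref{eq:converse} for those surfaces, and the present paper concerns the remaining non-ruled ones. For the opposite implication in dimensions $3$ and $4$ see~\cite{WZ}.

Pirozhkov~\cite{Pir1} classified the admissible subcategories supported on a single $(-1)$-curve. The preprint~\cite{Kri} states that admissible subcategories supported on an exceptional locus are generated by exceptional collections; we do not use this. The idea of moving a canonical form by $\Pic^0$ of a thickened curve, which we use in Lemma~\ref{lem:inexc}, is due to Pirozhkov~\cite{Pir2}.

Serre dimensions were introduced in~\cite{EL}, where it is observed that they can go up on passing to a component. Kuznetsov and Perry~\cite{KP} computed them for residual categories of Fano complete intersections. On Enriques surfaces the number $3$ is already visible through the $3$-spherical objects of~\cite{LNSZ}. A different categorical rationality criterion, by full exceptional collections of line bundles, is due to Lin and Zhang~\cite{LZ}.

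Section~\ref{sec:chains} follows the method of Ishii and Uehara~\cite{IU}, who simplified spherical objects on $A_n$-configurations by twists which lower generic lengths. For exceptional objects, the case of torsion sheaves on weak del Pezzo surfaces of type $A$ was studied in~\cite{CJ}, and the Hirzebruch surface $\Sigma_2$ in~\cite{IOU}. The quantity on which we induct is suggested by the description of such objects as arcs on a punctured surface~\cite{KS}, but that description is not used.

\section{Basics of Serre dimension}

We work over $\bC$. Throughout, $X$ is a smooth connected projective variety of dimension $n\ge2$, and $\omega=\omega_X$. Functors are derived, and $\Hom^*(F,G)=\bigoplus_i\Hom(F,G[i])[-i]$.

\begin{definition}[{\cite[Definition~5.3]{EL}}]\label{def:sdim}
Let $\cA\ne0$ be an admissible subcategory of $\D(X)$ with Serre functor $S_\cA$, and let $G,G'$ be classical generators of $\cA$. The \emph{upper Serre dimension} of $\cA$ is
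\[
\Sdim\cA=\limsup_{m\to\infty}\frac1m\max\{\,i\mid\Hom(G,S_\cA^mG'[-i])\ne0\,\}.
\]
\end{definition}

It is shown in~\cite[Section~5]{EL} that this number is independent of $G$ and $G'$, and that $\Sdim\D(X)=n$.

Let $E\in\D(X)$ be exceptional, that is, $\Hom^*(E,E)=\bC$. Its support is connected. It is not a point, for otherwise $E\otimes\omega\simeq E$ and Serre duality would give $\Hom(E,E[n])\neq0$. Put
\[
\cA=E^\perp=\{F\mid\Hom^*(E,F)=0\}.
\]
The inclusion of $\cA$ has a right adjoint $R$ and a left adjoint $L$, and the latter is given by the triangle
\begin{equation}\label{eq:mutation}
\Hom^*(E,F)\otimes E\to F\to LF\to\Hom^*(E,F)\otimes E[1].
\end{equation}
By adjunction and Serre duality, the functor
\[
\Phi\colon\cA\to\cA,\qquad\Phi(a)=L(a\otimes\omega^{-1})
\]
is isomorphic to $S_\cA^{-1}[n]$.

\begin{lemma}\label{lem:bounds}
In this situation the following hold.
\begin{enumerate}[\upshape(1)]
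\item Let $a\in\cA$, and let $m_l\to\infty$ and $d_l$ be integers such that $\Hom(\Phi^{m_l}a,E[-d_l])\ne0$ for all $l$. Then $\Sdim\cA\ge n+\limsup d_l/m_l$.
\item Let $G$ be a classical generator of $\cA$. If there are $c,d$ such that $\cH^i(\Phi^mG)=0$ for all $m\ge0$ and $i>c+dm$, then $\Sdim\cA\le n+d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Hom(G,S_\cA^mG'[-i])=\Hom(\Phi^mG,G'[mn-i])$. For (1), choose $G$ to contain $a$ and $G'$ to contain $RE$ as a direct summand. For (2), note that if $G'$ is concentrated in degrees $\ge c'$, then this group vanishes as soon as $c'+i-mn>c+dm$.
\end{proof}

The next lemma lets us realize Serre dual classes at a prescribed point.

\begin{lemma}\label{lem:local}
Let $F,G\in\D(X)$, and let $v\colon F\to G\otimes\omega[n]$ be a morphism whose localization at a closed point $x$ is non-zero. Then there is a non-zero morphism $\nu\colon G\to F$ whose restriction to $X\setminus\{x\}$ is zero.
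\end{lemma}

\begin{proof}
Put $P=G^\vee\otimes F$. By the compatibility of local duality with Serre duality, the map $H^0_x(X,P)\to H^0(X,P)=\Hom(G,F)$ is dual to the map from $H^n(X,P^\vee\otimes\omega)$ to the completed stalk of $\cH^n(P^\vee\otimes\omega)$ at $x$. The latter map does not kill $v$. Hence the former is non-zero, and we take $\nu$ in its image.
\end{proof}

\section{Pluricanonical forms and Serre dimension}

\subsection{The main estimate}

\begin{theorem}\label{thm:estimate}
Let $E\in\D(X)$ be exceptional and let $k\ge2$. Suppose that there is a morphism $\sigma\colon E\to E\otimes\omega^k$ which is an isomorphism at a non-closed point $\eta\in\Supp E$, and that $\Hom^*(E,E\otimes\omega^w)=0$ for $1<w<k$. Then
\[
\Sdim E^\perp\ge n+\frac{n-1}{k-1}.
\]
In particular, for $k=2$ the existence of $\sigma$ alone implies $\Sdim E^\perp\ge2n-1$.
\end{theorem}

\begin{proof}
Call a morphism \emph{visible} if it induces a non-zero map on the stalk at $\eta$ of some cohomology sheaf. Fix a closed point $x$ in the closure of $\eta$.

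There is an object of $\cA=E^\perp$ with a visible morphism to a shift of $E$. Indeed $\Hom^*(E,\cO_x)\ne0$, and the morphism $L\cO_x\to\Hom^*(E,\cO_x)\otimes E[1]$ of~\eqref{eq:mutation} is an isomorphism at $\eta$. By Lemma~\ref{lem:bounds}~(1), it is therefore enough to prove the following claim.
\begin{quote}
If $a\in\cA$ has a visible morphism to $E[-j]$, then $\Phi^{k-1}a$ has a visible morphism to $E[-j-(n-1)]$.
\end{quote}

Composing with $\sigma$, we get a visible morphism $a\to E\otimes\omega^k[-j]$. Suppose that $a'\in\cA$ has a visible morphism to $E\otimes\omega^{w}[-j]$ with $2<w\le k$. Its twist $a'\otimes\omega^{-1}\to E\otimes\omega^{w-1}[-j]$ has target in $\cA$ by assumption, so it factors through $\Phi a'$. The resulting morphism $\Phi a'\to E\otimes\omega^{w-1}[-j]$ is necessarily visible. After $k-2$ such steps and one more twist we have a visible morphism
\[
v\colon F\to E\otimes\omega[-j],\qquad F=\Phi^{k-2}a\otimes\omega^{-1}.
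\]

The localization of $v$ at $x$ is non-zero, since that at $\eta$ is. Lemma~\ref{lem:local} gives a non-zero morphism $\nu\colon E[-j-n]\to F$ which vanishes away from $x$, and in particular at $\eta$. Extend $\nu$ to a homogeneous basis of $\Hom^*(E,F)$. This exhibits $E[-j-n]$ as a direct summand of $\Hom^*(E,F)\otimes E$ on which the evaluation morphism equals $\nu$. Since $\nu_\eta=0$, the triangle~\eqref{eq:mutation} shows that the composition
\[
\Phi^{k-1}a=LF\to\Hom^*(E,F)\otimes E[1]\to E[-j-n+1]
\]
has a right inverse after localizing at $\eta$. As $E_\eta\ne0$, it is visible.
\end{proof}

\subsection{First applications}

Following~\cite{Oka}, for a morphism $f\colon X\to Y$ of varieties and an invertible sheaf $N$ on $X$ we write $\Bs_f(N)$ for the locus where the underived map $f^*f_*N\to N$ is not surjective.

\begin{corollary}\label{cor:baselocus}
Let $E$ be an exceptional object and $f\colon X\to Y$ a morphism which contracts $\Supp E$ to a point. If $\Sdim E^\perp<2n-1$, then $\Supp E\subseteq\Bs_f(\omega^2)$.
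\end{corollary}

\begin{proof}
Suppose that $x\in\Supp E$ is not in $\Bs_f(\omega^2)$. Then there is a section of $\omega^2$ over an open neighbourhood of $\Supp E$ which does not vanish at $x$. Morphisms between objects supported on $\Supp E$ can be computed on any such neighbourhood, so the section defines $\sigma\colon E\to E\otimes\omega^2$. This is an isomorphism at the generic point of a component of $\Supp E$ through $x$. That point is not closed, because $\Supp E$ is connected and is not a point. Now apply Theorem~\ref{thm:estimate}.
\end{proof}

\begin{remark}\label{rem:sharp}
Suppose that $\cO_X$ is exceptional. By~\eqref{eq:mutation} and Grothendieck vanishing, $\Phi$ raises the top degree of a complex by at most $n-1$. Hence $\Sdim\cO_X^\perp\le2n-1$ by Lemma~\ref{lem:bounds}~(2), with equality whenever $H^0(X,\omega^2)\ne0$.
\end{remark}

\begin{corollary}
If $\omega$ is nef and big and $\cO_X$ is exceptional, then $\Sdim\cO_X^\perp>n$.
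\end{corollary}

\begin{proof}
Let $k$ be the least positive integer with $H^0(X,\omega^k)\ne0$. Then $k\ge2$ since $H^n(X,\cO_X)=0$. For $1<w<k$ the sheaf $\omega^w$ has no sections, and it has no higher cohomology by Kawamata--Viehweg vanishing. So Theorem~\ref{thm:estimate} applies.
\end{proof}

\begin{corollary}\label{cor:rational}
Let $X$ be a surface with $p_g=q=0$. Then $\Sdim\cO_X^\perp\le2$ if $X$ is rational, and $\Sdim\cO_X^\perp=3$ otherwise.
\end{corollary}

\begin{proof}
If $X$ is not rational, then $H^0(X,\omega^2)\neq0$ by Castelnuovo's rationality criterion, and Remark~\ref{rem:sharp} applies.

Let $X$ be rational, so that $H^2(X,\omega^{-j})=0$ for all $j\ge0$. Choose a classical generator $G$ of $\cO_X^\perp$ concentrated in negative degrees. Let $\mathcal U$ be the closure under extensions of the objects $G\otimes\omega^{-j}$ and $\omega^{-j}[i]$ with $i,j\ge0$. It is stable under $-\otimes\omega^{-1}$, and $H^i(X,F)=0$ for $F\in\mathcal U$ and $i\ge2$. By~\eqref{eq:mutation} it is therefore stable under $L$. Thus every $\Phi^mG$ lies in $\mathcal U$ and is concentrated in degrees $\le0$. We conclude by Lemma~\ref{lem:bounds}~(2).
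\end{proof}

\section{Exceptional objects on non-ruled surfaces}

In this section and the next, $X$ is a surface with $\kappa(X)\ge0$, $K$ is its canonical divisor, and $f\colon X\to Y$ is the contraction to the minimal model. Thus $\omega_Y$ is nef and $\omega\simeq f^*\omega_Y(\Delta)$ for an effective divisor $\Delta$ supported on the exceptional locus $\Exc(f)$.

\begin{definition}
A \emph{$(-1)$-chain} is a reduced divisor $C_1+\dots+C_r\subseteq\Exc(f)$ such that $C_i\cdot C_{i+1}=1$, the $C_i$ are otherwise disjoint, $C_i^2=-2$ for $i<r$, and $C_r^2=-1$.
\end{definition}

For an integral curve $C\subset X$ and a torsion object $F\in\D(X)$, let $\ell_C(F)$ be the length of $\bigoplus_i\cH^i(F)$ at the generic point of $C$.

\subsection{The support}

The aim of this subsection is the following trichotomy.

\begin{proposition}\label{prop:trichotomy}
For an exceptional object $E\in\D(X)$ exactly one of the following holds.
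\begin{enumerate}[\upshape(A)]
\item $\Supp E=X$. In this case $p_g(X)=q(X)=0$ and $\Sdim E^\perp\ge3$.
\item $\Supp E$ is contained in $\Exc(f)$ and contains a curve of self-intersection $\le-3$. In this case $\Sdim E^\perp\ge3$.
\item $\Supp E$ is a $(-1)$-chain $\Gamma=C_1+\dots+C_r$. In this case the cohomology sheaves of $E$ are $\cO_\Gamma$-modules and $\ell_{C_r}(E)=1$.
\end{enumerate}
\end{proposition}

For the next three lemmas assume that $\Supp E\ne X$, and put
\[
\cE^i=\cExt^i(E,E),\qquad\cE=\bigoplus_i\cE^i.
\]
The stalk of $\cE^0$ at a point $x$ is the endomorphism ring of $E_x$ in the derived category of $\cO_{X,x}$. Let $\cO_W\subseteq\cE^0$ be the image of $\cO_X$. Then $W$ is a closed subscheme with underlying set $\Supp E$, and the cohomology sheaves of $E$ are $\cO_W$-modules. As $\dim W\le1$, the local-to-global spectral sequence gives, for any invertible sheaf $N$ on $X$, exact sequences
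\begin{equation}\label{eq:localglobal}
0\to H^1(\cE^{i-1}\otimes N)\to\Hom(E,E\otimes N[i])\to H^0(\cE^i\otimes N)\to0.
\end{equation}

\begin{lemma}\label{lem:cohomology}
We have
\[
H^0(\cE)=\bC,\quad H^1(\cE)=0,\quad H^0(\cE\otimes\omega)=0,\quad H^1(\cE\otimes\omega)=\bC.
\]
The scheme $W$ is an effective divisor with $H^0(\cO_W)=\bC$ and $H^0(\cO_W\otimes\omega)=0$.
\end{lemma}

\begin{proof}
The first two equalities follow from~\eqref{eq:localglobal}, since the identity is a non-zero section of $\cE^0$. By Serre duality $\Hom^*(E,E\otimes\omega)$ is spanned by one morphism $\tau\colon E\to E\otimes\omega[2]$. Lemma~\ref{lem:local}, applied to the identity of $E\otimes\omega[2]$, shows that $\tau$ vanishes on $X\setminus\{x\}$ for every closed point $x\in\Supp E$. There are at least two such points, so $\tau$ is locally zero everywhere. Now~\eqref{eq:localglobal} gives the other two equalities.

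In particular $\cE$ has no non-zero subsheaf of finite length. Hence $W$ has neither isolated nor embedded points, and it is a divisor. The last assertions follow from $\cO_W\subseteq\cE$.
\end{proof}

\begin{lemma}\label{lem:inexc}
The divisor $W$ is supported on $\Exc(f)$.
\end{lemma}

\begin{proof}
For an invertible sheaf $N$ on $W$, call a global section of $\cE^0\otimes N$ a \emph{unit} if it is invertible in each stalk of $\cE^0$ after locally trivializing $N$. Those $N\in\Pic^0(W)$ for which a unit exists form a subgroup.

This subgroup contains a neighbourhood of the origin. Indeed, since $H^1(\cE^0)=0$, cohomology and base change extends the section $1\in H^0(\cE^0)$ to a family of sections $u_N\in H^0(\cE^0\otimes N)$ for $N$ near the origin. By Nakayama's lemma and the properness of $W$, multiplication by $u_N$ is surjective, hence bijective, for $N$ near the origin. As $\Pic^0(W)$ is a connected algebraic group, a unit exists for every $N\in\Pic^0(W)$.

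The sheaf $f^*\omega_Y$ has non-negative degree on each component of $W$. Choosing local curves transversal to the components, we find an effective Cartier divisor $D$ on $W$, with finite support, which has the same degrees. An invertible sheaf on a proper curve belongs to $\Pic^0$ if it has degree zero on every component~\cite[Section~9.2]{BLR}. So $f^*\omega_Y|_W\simeq N(D)$ with $N\in\Pic^0(W)$. Multiplying a unit of $\cE^0\otimes N$ by the equations of $D$ and $\Delta$, we obtain a section of $\cE^0\otimes\omega$ which is non-zero at the generic point of every component of $W$ not contained in $\Exc(f)$. By Lemma~\ref{lem:cohomology} there is no such component.
\end{proof}

\begin{lemma}\label{lem:total}
There are a birational morphism $g\colon X\to X'$ of smooth surfaces over $Y$ and a $(-1)$-curve $C'\subset X'$ such that $W=g^*C'$.
\end{lemma}

\begin{proof}
Since $R^1f_*\cO_X=0$, Lemma~\ref{lem:inexc} gives $H^1(\cO_W)=0$. Thus $\chi(\cO_W)=1$, that is, $W^2+K\cdot W=-2$. On the other hand
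\[
1+K\cdot W=\chi(\cO_W\otimes\omega)\le0
\]
by Lemma~\ref{lem:cohomology}. Hence $W^2\ge-1$.

Factor $f$ into blow-ups of points. The total transforms $e_i$ of their exceptional curves form a basis of the group of divisors supported on $\Exc(f)$, and $e_i\cdot e_j=-\delta_{ij}$. As $W$ is non-zero and effective, it is one of the $e_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trichotomy}]
Suppose first that $\Supp E=X$. Since $\Hom(E,E\otimes\omega)=0$, we have $p_g=0$. Since $\Hom^*(E,E)=\bC$, cohomology and base change extends the identity of $E$ to isomorphisms $E\simeq E\otimes N$ for $N$ in a neighbourhood of the origin of $\Pic^0(X)$. Hence $E\simeq E\otimes N$ for all $N\in\Pic^0(X)$. Taking the determinant of a cohomology sheaf of positive rank, we see that $\Pic^0(X)$ is killed by a positive integer, so $q=0$. As $X$ is not rational, $H^0(X,\omega^2)\ne0$ by Castelnuovo's criterion. Theorem~\ref{thm:estimate} gives (A).

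Suppose now that $\Supp E\ne X$, and write $W=g^*C'$ as in Lemma~\ref{lem:total}. Let $C_1$ be the strict transform of $C'$. It has coefficient $1$ in $W$, we have $W\cdot C_1=-1$, and $W\cdot C=0$ for all other components $C$ of $W$.

Assume that we have found a chain of components $C_1,\dots,C_j$ with coefficient $1$ in $W$, such that $C_1,\dots,C_{j-1}$ are $(-2)$-curves disjoint from $W_j=W-C_1-\dots-C_j$. Both for $j=1$ and for $j>1$ one computes
\begin{equation}\label{eq:residual}
W_j\cdot C_j=-1-C_j^2.
\end{equation}
If $C_j^2=-2$, then exactly one component $C_{j+1}$ of $W_j$ meets $C_j$. It does so transversally at one point and has coefficient $1$, so we can continue. We stop at the first index $r$ with $C_r^2\ne-2$, and put $\Gamma=C_1+\dots+C_r$.

Suppose that $C_r^2=-b\le-3$. The kernel of $\cO_W\to\cO_{W_r}$ is $\cO_\Gamma(-W_r)$. By~\eqref{eq:residual}, the invertible sheaf $\cO_\Gamma(2K-W_r)$ has degree $0$ on $C_1,\dots,C_{r-1}$ and degree
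\[
2(b-2)-(b-1)=b-3\ge0
\]
on $C_r$. So it is globally generated. We obtain a section of $\cO_W\otimes\omega^2\subseteq\cE^0\otimes\omega^2$ which is invertible at the generic point of $C_r$. By~\eqref{eq:localglobal} it lifts to a morphism $\sigma\colon E\to E\otimes\omega^2$, and Theorem~\ref{thm:estimate} gives (B).

Suppose finally that $C_r^2=-1$. Then $W_r$ is disjoint from $\Gamma$ by~\eqref{eq:residual}. As $W$ is connected, $W=\Gamma$ is a $(-1)$-chain. Over the discrete valuation ring at the generic point of $C_r$, the object $E$ is a direct sum of $\ell=\ell_{C_r}(E)$ shifts of the residue field, so $\cE$ has length $2\ell^2$ there. Since $K\cdot C_r=-1$ and $K\cdot C_i=0$ for $i<r$, Lemma~\ref{lem:cohomology} and Riemann--Roch give
\[
-2=\chi(\cE\otimes\omega)-\chi(\cE)=K\cdot c_1(\cE)=-2\ell^2.
\]
Hence $\ell=1$, and (C) holds.
\end{proof}

\subsection{Objects on a \texorpdfstring{$(-1)$}{(-1)}-chain}\label{sec:chains}

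If $C$ is a $(-2)$-curve, then $S=\cO_C(a)$ is a spherical object. By~\cite{ST} there is an autoequivalence $T_S$ of $\D(X)$ with triangles
\begin{equation}\label{eq:twist}
\Hom^*(S,F)\otimes S\to F\to T_SF,\qquad T_S^{-1}F\to F\to\Hom^*(F,S)^\vee\otimes S.
\end{equation}

\begin{proposition}\label{prop:chain}
Let $\Gamma=C_1+\dots+C_r$ be a $(-1)$-chain and $E$ an exceptional object with $\Supp E\subseteq\Gamma$. Then a composition of functors $T^{\pm1}_{\cO_{C_i}(a)}$ with $i<r$ takes $E$ to a shift of an invertible sheaf on $C_r$.
\end{proposition}

Fix $\Gamma$ and $E$ as in the proposition, and put $M=\bigoplus_i\cH^i(E)$. Only case (C) of Proposition~\ref{prop:trichotomy} is possible. So $M$ is an $\cO_\Gamma$-module, its support is a subchain containing $C_r$, and $\ell_{C_r}(E)=1$. Subchains are always understood to be connected.

\begin{lemma}\label{lem:rigid}
We have $\Ext^1(M,M)=0$, and $M$ is a direct sum of invertible sheaves on subchains of $\Gamma$.
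\end{lemma}

\begin{proof}
The spectral sequence
\[
E_2^{p,q}=\bigoplus_i\Ext^p(\cH^i(E),\cH^{i+q}(E))\Rightarrow\Hom(E,E[p+q])
\]
is concentrated in $0\le p\le2$, so the column $p=1$ survives. The abutment is one-dimensional, and the identity survives in $E^{0,0}$. Hence $\Ext^1(M,M)=0$.

We check that $M$ is pure by the usual argument of Mukai. Let $M_0\subseteq M$ be the maximal subsheaf of finite length. Then $\Hom(M_0,M/M_0)=0$, and $\Ext^2(M/M_0,M_0)=0$ by Serre duality. So in
\[
\Ext^1(M,M_0)\to\Ext^1(M_0,M_0)\to\Ext^1(M_0,M)
\]
the first map is surjective and the second is injective. The composition factors through $\Ext^1(M,M)=0$. Thus $\Ext^1(M_0,M_0)=0$, and $\chi(M_0,M_0)=0$ forces $M_0=0$.

Finally, every pure one-dimensional sheaf on a reduced nodal chain of projective lines is a direct sum of invertible sheaves on subchains~\cite[Lemma~6.1]{IU}.
\end{proof}

We decompose each $\cH^i(E)$ in this way and refer to the resulting invertible sheaves as the \emph{summands}.

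Let $C=C_j$ with $j<r$, and let $S=\cO_C(a)$. For $F$ supported on $\Gamma$, put $h=\dim\Hom^*(S,F)$, which equals $\dim\Hom^*(F,S)$ by Serre duality. The long exact sequences of~\eqref{eq:twist} give
\begin{equation}\label{eq:length}
\ell_C(T_S^{\pm1}F)=\ell_C(F)+h-2s_\pm.
\end{equation}
Here $s_+$ (resp.\ $s_-$) is the length, at the generic point of $C$, of the image of the map induced on cohomology sheaves by the evaluation (resp.\ coevaluation) morphism. The lengths along the other curves do not change.

Let $N$ be an invertible sheaf on a subchain $I\supseteq C$. We write $d(N)=\deg N|_C$, and we let $\nu(N)\in\{0,1,2\}$ be the number of components of $I$ adjacent to $C$. With $d=d(N)$ and $\nu=\nu(N)$, the largest subsheaf of $N$ supported on $C$ is $\cO_C(d-\nu)$, and $I\cdot C=\nu-2$. Therefore
\begin{equation}\label{eq:homs}
\begin{gathered}
\dim\Hom(S,N)=\max(0,d-\nu-a+1),\\
\dim\Ext^2(S,N)=\dim\Hom(N,S)=\max(0,a-d+1),\qquad\chi(S,N)=2-\nu.
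\end{gathered}
\end{equation}
From~\eqref{eq:length} and~\eqref{eq:homs} one reads off the following values.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
N&\dim\Ext^{0,1,2}(S,N)&\ell_C(T_SN)&\ell_C(T_S^{-1}N)\\ \hline
\nu=1,\ d=a+1&1,0,0&0&2\\
\nu=1,\ d=a&0,0,1&2&0\\
\nu=2,\ d=a+1&0,0,0&1&1\\
\nu=2,\ d=a+2&1,1,0&1&3\\
\text{support meets $C$ in a point}&0,1,0&1&1
\end{array}
\end{equation}

A single twist need not shorten $E$. The following weaker statement is what we can guarantee. In it, a missing neighbour of $C_1$ is treated as a curve along which the length is $0$.

\begin{lemma}\label{lem:step}
Let $C=C_j$ with $j<r$, and let $C_-,C_+$ be its two neighbours in either order. Write $\ell,\ell_-,\ell_+$ for the lengths of $E$ along $C,C_-,C_+$. Suppose that $\ell-\ell_-$ is positive and odd and that $\ell-\ell_+$ is even. Then there are $a\in\bZ$ and $\epsilon\in\{\pm1\}$ such that
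\[
\ell_C\bigl(T^{\epsilon}_{\cO_C(a)}E\bigr)<\max(\ell,\ell_+).
\]
\end{lemma}

\begin{proof}
For every $a$, the number $h=\dim\Hom^*(\cO_C(a),E)$ is odd, because
\begin{equation}\label{eq:odd}
h\equiv C\cdot c_1(E)\equiv\ell_-+\ell_+\pmod2.
\end{equation}

\smallskip\noindent
\emph{Case 1: some summand is of the form $S=\cO_C(a)$.}
Then $\Ext^1(S,M)=0$. Call a morphism a \emph{ghost} if it induces zero on all cohomology sheaves.

We first observe that the composition of ghosts $\alpha\colon S\to E[i]$ and $\beta\colon E[i]\to S[2]$ is zero. Indeed $\alpha$ factors through $\tau^{\le-1}(E[i])$, and then through $\tau^{\le-2}(E[i])$ because $\Ext^1(S,M)=0$. A morphism from $\tau^{\le-2}(E[i])$ to $S[2]$ is determined by its effect on $\cH^{-2}$, so the restriction of $\beta$ is zero.

Next, either all morphisms from $S$ to shifts of $E$ are ghosts, or all morphisms from $E$ to shifts of $S$ are ghosts. To see this, note that any non-zero map $S\to M$ is injective, as $M$ is pure. If there were non-ghosts in both directions, their composition $E\to S[i]\to E[i']$ would be non-zero and hence an isomorphism. Then $E$ would be a shift of $S$, which is not exceptional.

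The composition pairing $\Hom(S,E[i])\times\Hom(E[i],S[2])\to\Ext^2(S,S)=\bC$ is perfect. So the two observations imply that one of the natural maps
\[
\Hom^*(S,E)\to\Hom(S,M),\qquad\Hom^*(E,S)\to\Hom(M,S)
\]
is injective. Also, for every summand $N$ whose support contains $C$, the vanishing of $\Ext^1(S,N)$ and~\eqref{eq:homs} give $d(N)-\nu(N)\le a+1$ and $d(N)\ge a-1$.

Suppose that the first map is injective. The image $Q\subseteq M$ of the evaluation map is a vector bundle of rank $s_+$ on $C$. It is contained in a direct sum of sheaves $\cO_C(c)$ with $c\le a+1$, so it is itself such a sum. Hence $h\le\dim\Hom(S,Q)\le2s_+$.

Suppose that the second map is injective. The image $Q$ of $M$ under the coevaluation map is a vector bundle of rank $s_-$ on $C$. It is a quotient of a direct sum of sheaves $\cO_C(c)$ with $c\ge a-1$, so it is itself such a sum. Hence $h\le\dim\Hom(Q,S)\le2s_-$.

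In both situations the inequality $h\le2s_\pm$ is strict because $h$ is odd. By~\eqref{eq:length}, the corresponding twist has length less than $\ell$ along $C$.

\smallskip\noindent
\emph{Case 2: no summand has support $C$.}
We count the summands according to their supports:
\begin{itemize}
\item $t$ of them contain $C_-$, $C$ and $C_+$;
\item $n_+$ contain $C$ and $C_+$ but not $C_-$;
\item $n_-$ contain $C$ and $C_-$ but not $C_+$;
\item $k$ meet $C$ in a point.
\end{itemize}
Since $\ell>\ell_-$, we have $n_+>0$. The supports of two summands $N,N'$ never meet in a single point, since then $\chi(N,N')=-1$ would contradict Lemma~\ref{lem:rigid}. Hence the $k$ summands of the last kind all contain $C_+$, and $kn_-=0$. It follows that
\begin{equation}\label{eq:counts}
n_+=\ell-\ell_-\text{ is odd},\qquad\max(\ell,\ell_+)=t+k+n_++n_-.
\end{equation}

Let $N,N'$ be summands whose supports $I,I'$ contain $C$. Let $\mu$ be the number of components of the subchain $I\cap I'$ adjacent to $C$. The sheaf $\cExt^1(N,N')$ is the invertible sheaf $N'\otimes N^{-1}\otimes\cO_X(I)$ on $I\cap I'$, where all three factors are restricted to $I\cap I'$ in the underived sense. It has no global sections, as $\Ext^1(N,N')=0$ surjects onto them. Its largest subsheaf supported on $C$ has degree $d(N')-d(N)+\nu(N)-2-\mu$. This must be negative, so
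\[
d(N')-d(N)\le1-\nu(N)+\mu.
\]
Applying this to both $(N,N')$ and $(N',N)$, we obtain the following.
\begin{enumerate}[(i)]
\item Among the $n_+$ summands, the degrees on $C$ differ by at most $1$.
\item Each of the $n_-$ summands has the same degree on $C$ as each of the $n_+$ summands.
\item If $\nu(N)=1$ and $\nu(N')=2$, then $d(N')\in\{d(N),d(N)+1\}$.
\end{enumerate}

The function $\ell_C$ is subadditive in triangles, and $E$ is an iterated extension of shifts of the summands. Hence $\ell_C(T_S^{\pm1}E)\le\sum_N\ell_C(T_S^{\pm1}N)$, where summands disjoint from $C$ contribute nothing.

If all summands with $\nu=1$ have the same degree $d$ on $C$, take $S=\cO_C(d-1)$. By (iii) and~\eqref{eq:table} we get $\ell_C(T_SE)\le t+k$.

Otherwise $n_-=0$ by (ii). By (i) the $n_+$ summands have exactly two degrees $d$ and $d+1$, and by (iii) the $t$ summands have degree $d+1$. Take $S=\cO_C(d)$. Since $n_+$ is odd, one of the two degrees occurs at most $(n_+-1)/2$ times among the $n_+$ summands. By~\eqref{eq:table}, one of the objects $T_S^{\pm1}E$ has length at most $t+k+n_+-1$ along $C$.

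In both situations the assertion follows from~\eqref{eq:counts}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Write $\ell_j=\ell_{C_j}(E)$ and $\ell_0=0$. The divisors $C_i+\dots+C_r$ form an orthogonal basis of the lattice spanned by $\Gamma$, and each has square $-1$. Since $c_1(E)^2=-\chi(E,E)=-1$, there is an index $i$ with $c_1(E)=\pm(C_i+\dots+C_r)$. Thus $\ell_j$ is odd exactly when $j\ge i$. We argue by induction on the pair
\[
\Bigl(\ \sum_j\ell_j-\max(\ell_{i-1},\ell_i),\quad\max(\ell_{i-1},\ell_i)\ \Bigr)\in\bZ_{\ge0}^2,
\]
ordered lexicographically.

The numbers $\ell_{i-1}$ and $\ell_i$ have different parities. Let $C$ be the curve with the larger one; if $i=1$, this is $C_1$. If $C=C_r$, then $1=\ell_r>\ell_{r-1}$. So $\Supp E=C_r$, and $E$ is a shift of an invertible sheaf on $C_r$ by Lemma~\ref{lem:rigid}.

Otherwise Lemma~\ref{lem:step} applies to $C$, with $C_-$ the other one of $C_{i-1}$ and $C_i$. Let $E'$ be the twist it provides, and let $\ell'=\ell_C(E')<\max(\ell,\ell_+)$. This is again an exceptional object supported on $\Gamma$. By~\eqref{eq:length} and~\eqref{eq:odd}, $\ell'$ and $\ell$ have different parities. So for $E'$ the change of parity occurs between $C$ and $C_+$, and the first entry of the pair changes by $\ell'-\max(\ell',\ell_+)$. If $\ell'<\ell_+$, it decreases. If $\ell'\ge\ell_+$, it stays the same, while the second entry drops from $\ell$ to $\ell'<\ell$. This completes the induction.
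\end{proof}

\section{The categorical minimal model program}

\begin{theorem}\label{thm:main}
Let $X$ be a surface with $\kappa(X)\ge0$ and $E\in\D(X)$ an exceptional object. The following are equivalent.
\begin{enumerate}[\upshape(1)]
\item $\Sdim E^\perp<3$.
\item $\Sdim E^\perp=2$.
\item $E^\perp$ is equivalent to the derived category of a smooth projective surface.
\item There are a $(-1)$-curve $C\subset X$ and an autoequivalence $\Psi$ of $\D(X)$ such that $\Psi(E)\simeq\cO_C$.
\item $\Supp E$ is a $(-1)$-chain.
\end{enumerate}
In this case $\Psi$ takes $\langle E^\perp,E\rangle$ to the decomposition~\eqref{eq:orlov} given by the contraction of $C$.
\end{theorem}

\begin{proof}
The implication (1)$\Rightarrow$(5) is Proposition~\ref{prop:trichotomy}. If (5) holds, then Proposition~\ref{prop:chain} takes $E$ to an object $\cO_C(a)[i]$ with $C$ a $(-1)$-curve. Tensoring with $\cO_X(aC)[-i]$ gives (4). If (4) holds, then $\Psi(E^\perp)=\cO_C^\perp=g^*\D(X')$ by~\eqref{eq:orlov}, which proves (3) and the last assertion. The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are clear.
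\end{proof}

\begin{corollary}\label{cor:mmp}
Let $X$ be a surface with $\kappa(X)\ge0$ and minimal model $Y$. Let
\[
\D(X)=\cA_0\supset\cA_1\supset\dots\supset\cA_m
\]
be a chain such that, for $1\le i\le m$, we have $\cA_{i-1}=\langle\cA_i,E_i\rangle$ with $E_i$ exceptional and $\Sdim\cA_i<3$. Then there are contractions of $(-1)$-curves
\[
X=X_0\to X_1\to\dots\to X_m
\]
with $\cA_i\simeq\D(X_i)$. In particular $m\le\rho(X)-\rho(Y)$. The chain cannot be prolonged if and only if equality holds, and then $\cA_m\simeq\D(Y)$.
\end{corollary}

\begin{proof}
Given $\cA_{i-1}\simeq\D(X_{i-1})$, apply Theorem~\ref{thm:main} to the image of $E_i$ to obtain $X_i$. By Theorem~\ref{thm:main} and~\eqref{eq:orlov}, the chain can be prolonged if and only if $X_m$ contains a $(-1)$-curve. Since the minimal model is unique, this happens if and only if $\rho(X_m)>\rho(Y)$.
\end{proof}

We finish by listing the surfaces on which~\eqref{eq:converse} holds for all exceptional objects, with no condition on the Serre dimension. The list shows that Examples~\ref{ex:acyclic} and~\ref{ex:total} illustrate the only two sources of failure.

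\begin{corollary}
Let $X$ be a surface with $\kappa(X)\ge0$, and let $f\colon X\to Y$ be the contraction to its minimal model. The following are equivalent.
\begin{enumerate}[\upshape(1)]
\item Every exceptional object of $\D(X)$ is the structure sheaf of a $(-1)$-curve up to an autoequivalence.
\item $p_g(X)+q(X)>0$ and $-K$ is $f$-nef.
\end{enumerate}
\end{corollary}

\begin{proof}
The divisor $-K$ is $f$-nef if and only if $\Exc(f)$ contains no curve of self-intersection $\le-3$. So (2) excludes cases (A) and (B) of Proposition~\ref{prop:trichotomy}, and (1) follows from Theorem~\ref{thm:main}.

Conversely, if $p_g=q=0$, then $\cO_X$ is an exceptional object of type (A). If $\Exc(f)$ contains a curve of self-intersection $\le-3$, that curve is the strict transform of a $(-1)$-curve $C'$ under some birational morphism $g\colon X\to X'$ of smooth surfaces. Then $g^*\cO_{C'}$ is an exceptional object of type (B). In both cases (1) fails by Theorem~\ref{thm:main}.
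\end{proof}

\end{document}
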